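\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\et}{\text{\'et}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Oo}{\mathcal{O}}
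\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\Zz}{\mathcal{Z}}

\begin{document}

\title[Finite fibrations and retracts of projective varieties]{Finite fibrations and applications to the homotopy types of smooth projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14F35, 14F45, 55P62}

\begin{abstract}
We prove that, for a simply connected finite complex, being a homotopy retract of a smooth complex projective variety depends only on the rational homotopy type. Such a complex is a retract of a simply connected smooth projective variety if and only if it is formal and its rational cohomology algebra is a retract of the cohomology of such a variety. Up to retracts, there are therefore no integral or $p$-adic restrictions beyond the rational ones. The proof rests on a factorization theorem which extends Serre's realization of finite groups to fibrations with finite homotopy groups over any smooth projective base. As a first application, simply connected finite suspensions, $H$-spaces and complexes with finite homology are retracts of smooth projective varieties. As a second application, the $E_\infty$-algebra of mod $p$ cochains of every simply connected finite complex is a homotopy colimit of cochain algebras of smooth projective varieties.
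\end{abstract}

\maketitle

\section{Introduction}

Hodge theory places strong restrictions on the rational homotopy types of complex algebraic varieties. A smooth projective variety is formal, by the theorem of Deligne, Griffiths, Morgan and Sullivan \cite{DGMS}, and the minimal model of any smooth variety carries weights \cite{Mo}. The $p$-adic and integral homotopy types are encoded, following Mandell \cite{Ma1}, \cite{Ma2}, by the $E_\infty$-algebra of singular cochains. Chataur and Cirici \cite{CC} have endowed this algebra with a weight filtration over any coefficient ring, and Cirici and Horel \cite{CH} have obtained formality results with torsion coefficients for varieties with suitably pure cohomology. Behind this work lies a basic question: which restrictions does an algebraic structure impose on a homotopy type, in addition to the rational ones? A $p$-adic form of it is also raised in \cite{HW}.

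Restrictions on projective varieties are of two kinds. Some, such as Poincar\'e duality or the hard Lefschetz theorem, are lost on passing to a homotopy retract. Others, such as formality or the vanishing of a Massey product or of a higher order operation, are inherited by retracts. In this paper, we show that for simply connected spaces all restrictions of the second kind are rational. Our main result (Theorem \ref{main}) is the following converse to the formality theorem.

\medskip
\noindent\textit{A simply connected finite complex $K$ is a homotopy retract of a simply connected smooth projective variety if and only if $K$ is formal and $H^*(K,\QQ)$ is a retract, as a graded algebra, of the rational cohomology of a simply connected smooth projective variety.}
\medskip

The variety may be taken of any complex dimension $d\geq \max(2,\dim K)$, regardless of the torsion in $K$. If arbitrary fundamental groups are allowed for the varieties, it remains true that being a retract depends only on the rational homotopy type (Theorem \ref{invariance}).

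The closest earlier results originate in Serre's theorem that every finite group $G$ is the fundamental group of a smooth projective variety \cite{Se1}. Atiyah and Hirzebruch \cite{AH} used his construction to approximate $BG\times\CC\PP^\infty$ by such varieties, and Ekedahl \cite{Ek2} extended this to reductive groups. Ekedahl also found smooth projective varieties with non-zero Massey products modulo $p$ \cite{Ek1}, and Rudyak and Tralle \cite{RT} obtained simply connected examples modulo $3$ by blowing up. Cohomological approximations of Eilenberg--MacLane spaces are studied by Yagita \cite{Ya}. These constructions start from particular spaces with an evident algebraic model. They do not allow one to prescribe a Postnikov tower, or the way in which torsion is attached to a given rational homotopy type.

\medskip
\textbf{The factorization theorem}.
Let $X$ be a smooth projective variety and let $E\to X$ be a topological fibration whose fibre is connected and has finite homotopy groups. We prove in Theorem \ref{factorization} that every map from a finite connected complex to $E$ factors, up to homotopy, through a smooth projective variety $X'$ which is algebraic over $X$ and has the same fundamental group as $E$. Serre's theorem is the case in which $X$ is a point and $E=BG$.

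The proof has three steps. We first factor the map through a smooth affine variety, using the \'etale cohomology of rings of continuous functions and Gabber's affine base change theorem. This gives no control of the fundamental group, and the second step is the central one. We embed the affine variety in a larger one, still mapping to $E$, whose general fibre over $X$ is unirational. To do so, we glue it along an open subset to a twisted linear quotient by a finite group, and then make the pushout smooth by an affine blow-up. In the third step we compactify by a root stack and take a linear section, in the manner of Godeaux and Serre.

\medskip
\textbf{Retracts of projective varieties}.
The main theorem follows by applying the factorization theorem to a fibration built from a rational self-equivalence of $K$. As a consequence, every simply connected finite complex which is rationally a product of wedges of spheres and simply connected smooth projective varieties is a retract of a simply connected smooth projective variety (Corollary \ref{spheres}). This covers suspensions, $H$-spaces and complexes with finite homology. We also show that an arbitrary simply connected finite complex, formal or not, has the cochains with finite coefficients of a tower of simply connected smooth projective varieties (Corollary \ref{tower}).

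What remains of the retract problem is a question about graded algebras over $\QQ$. We do not decide whether the cohomological condition in the main theorem holds for every formal complex.

\medskip
The paper is organized as follows. In Section \ref{SecLifts} we give a criterion for extending lifts along a finite fibration and verify it in four situations. Section \ref{SecFact} contains the proof of the factorization theorem. In Section \ref{SecRetracts} we deduce the results on retracts and give the applications.

\section{Lifts along finite fibrations}\label{SecLifts}

In this section we show that a lifting problem with finite homotopy groups is controlled by cohomology with finite coefficients. We then collect the comparison results to which this will be applied.

\subsection{Preliminaries}
Varieties are irreducible and defined over $\CC$. When topological notions are applied to a scheme of finite type, they refer to its space of complex points. All spaces have the homotopy type of CW complexes. A map is \textit{$d$-connected} if it is bijective on $\pi_i$ for $i<d$ and surjective on $\pi_d$. We write $|\Xx|$ for the homotopy type of a quotient stack $\Xx$, given by the Borel construction (see \cite{No}).

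We use the following facts from \cite{SGA4} without further comment. For schemes of finite type over $\CC$, finite covering spaces are algebraic, and \'etale cohomology with finite locally constant coefficients agrees with singular cohomology. \'Etale cohomology takes cofiltered limits of affine schemes to colimits.

Throughout this section, $X$ is a smooth projective variety. We fix a Jouanolou device $J\to X$, that is, a smooth affine variety which is a Zariski locally trivial bundle of affine spaces over $X$ \cite{Jo}. A \textit{finite local system} is a local system of finite abelian groups on $X$. We denote its pullbacks by the same symbol.

\begin{definition}
A fibration $E\to X$ is \textit{finite} if its fibre is simply connected and has finitely many non-zero homotopy groups, all of them finite. A \textit{lift} of a space $Y$ over $X$ is a map $Y\to E$ over $X$. Given a map $T\to Y$ over $X$, a lift of $T$ \textit{extends to $Y$} if it is homotopic over $X$ to the restriction of a lift of $Y$.
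\end{definition}

\begin{definition}
Let $T$ be a space over $X$. An \textit{approximation} of $T$ is a cofiltered system $(Y_\lambda)$ with compatible maps $T\to Y_\lambda$, in the homotopy category of spaces over $X$, such that
\[\varinjlim_\lambda H^*(Y_\lambda,\Aa)\lra H^*(T,\Aa)\]
is an isomorphism for every finite local system $\Aa$.
\end{definition}

\begin{lemma}\label{extension}
Let $E\to X$ be a finite fibration and $(Y_\lambda)$ an approximation of $T$. Then every lift of $T$ extends to some $Y_\lambda$.
\end{lemma}
\begin{proof}
Let $E=E_N\to\cdots\to E_1=X$ be the Moore--Postnikov tower. Since the fibre is simply connected, its $n$-th homotopy group defines a finite local system $\Aa_n$, and $E_n\to E_{n-1}$ is classified by a class $\kappa_n\in H^{n+1}(E_{n-1},\Aa_n)$. For $Y$ over $X$, consider the map
\[[Y,E_n]_X\lra [Y,E_{n-1}]_X\]
on homotopy classes over $X$. Its image consists of the $y$ with $y^*\kappa_n=0$. Its non-empty fibres are the orbits of an action of $H^n(Y,\Aa_n)$, which is natural in $Y$.

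Let $t_n:T\to E_n$ be the projections of the given lift, and assume that $t_{n-1}$ extends to $y:Y_\lambda\to E_{n-1}$. The class $y^*\kappa_n$ vanishes on $T$, so it vanishes at a later stage of the system. There $y$ lifts to a map $y'$ into $E_n$. The restriction of $y'$ to $T$ differs from $t_n$ by the action of a class in $H^n(T,\Aa_n)$. This class comes from a still later stage, and acting by it on $y'$ gives an extension of $t_n$.
\end{proof}

\subsection{Approximations by algebraic varieties}
The cohomological comparison in the next lemma is known. See \cite[Corollary 4.35]{HHL}, and \cite{Be} for a holomorphic analogue. We include the short proof.

\begin{lemma}\label{continuous}
Let $K$ be a finite complex with a continuous map $K\to J$, and let $R$ be the $\Oo(J)$-algebra of continuous complex functions on $K$. As $S$ runs over the finitely generated $\Oo(J)$-subalgebras of $R$, the evaluation maps $K\to\Spec S$ form an approximation of $K$.
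\end{lemma}
\begin{proof}
In the limit, the evaluation maps define a morphism of topoi $\varepsilon:K\to(\Spec R)_\et$. We must show that $\varepsilon^*:H^*_\et(\Spec R,\Aa)\to H^*(K,\Aa)$ is bijective.

The maximal ideals of $R$ are the ideals $\mathfrak m_x$ of functions vanishing at a point $x\in K$. Distinct points are separated by functions with product zero, so each prime $\mathfrak p$ lies in a unique $\mathfrak m_x$. Put $\rho(\mathfrak p)=x$. For $N\subset K$ open, $\rho^{-1}(N)$ is the union of the principal open sets $D(\varphi)$ with $\varphi$ having closed support in $N$. Hence $\rho$ is continuous and $\rho\varepsilon$ is the identity.

The systems of open sets $\{\rho^{-1}(N)\}_{x\in N}$ and $\{D(\varphi)\}_{\varphi(x)\neq0}$ are mutually cofinal. Therefore, for $\rho:(\Spec R)_\et\to K$ we have
\[(R^i\rho_*\Aa)_x=H^i_\et(\Spec R_{\mathfrak m_x},\Aa).\]
The ring $R_{\mathfrak m_x}$ consists of the germs of continuous functions at $x$. It has residue field $\CC$, and it is henselian because simple roots of polynomials vary continuously. Thus $R^i\rho_*\Aa=0$ for $i>0$, and the natural map $\rho_*\Aa\to\varepsilon^*\Aa$ is an isomorphism. The Leray isomorphism $H^*(K,\rho_*\Aa)\cong H^*_\et(\Spec R,\Aa)$ is then inverse to $\varepsilon^*$.
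\end{proof}

\begin{lemma}\label{henselian}
Let $W$ be an affine variety over $X$ and $Z\subset W$ a closed subscheme. The affine \'etale neighbourhoods of $Z$ in $W$ form an approximation of $Z$.
\end{lemma}
\begin{proof}
Their limit is the henselization of $W$ along $Z$. By Gabber's theorem \cite{Ga}, it has the same \'etale cohomology as $Z$ with coefficients in any torsion sheaf.
\end{proof}

\begin{lemma}\label{milnor}
Let $U$ and $V$ be affine varieties over $J$, let $U^0\subset U$ be a non-empty affine open subset, and let $s:U^0\to V$ be a closed immersion over $J$. Put
\[R=\{f\in\Oo(V)\,;\ s^*f\in\Oo(U)\}.\]
As $S$ runs over the finitely generated $\Oo(J)$-subalgebras of $R$, the varieties $\Spec S$ form an approximation of the homotopy pushout $T$ of $U\leftarrow U^0\to V$.
\end{lemma}
\begin{proof}
The inclusion $R\to\Oo(V)$ identifies the kernels of the surjections $R\to\Oo(U)$ and $\Oo(V)\to\Oo(U^0)$, so these four rings form a Milnor square. \'Etale cohomology with coefficients in a torsion sheaf takes Milnor squares to homotopy cartesian squares \cite[Theorems 1.12 and 5.4]{BM}. Hence $R\Gamma_\et(\Spec R,\Aa)$ is the homotopy fibre product of the cochains of $U$ and $V$ over those of $U^0$. This is the cochain complex of $T$.
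\end{proof}

Let $\ov Y$ be a smooth projective variety over $X$ and $D\subset\ov Y$ a simple normal crossings divisor with complement $Y$. Denote by $\Yy_m$ the stack obtained by extracting an $m$-th root of each component of $D$ \cite{Ca}. It is a smooth proper Deligne--Mumford stack with coarse space $\ov Y$, and it contains $Y$ as an open substack. Its stabilizers act faithfully on the sum of the tautological root line bundles. The following is a simple case of the comparison in \cite{CSST}.

\begin{lemma}\label{roots}
The spaces $|\Yy_m|$, ordered by divisibility, form an approximation of $Y$.
\end{lemma}
\begin{proof}
Take a small polydisc in $\ov Y$ centred at a point lying on $k$ components of $D$. The local system is constant there, with stalk $A$. The inverse images of the polydisc in $Y$ and in $|\Yy_m|$ have the homotopy types of $B\ZZ^k$ and $B(\ZZ/m)^k$, and
\[\varinjlim_m H^*((\ZZ/m)^k,A)\cong H^*(\ZZ^k,A).\]
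Cohomology of the compact space $\ov Y$ commutes with filtered colimits of sheaves, so the result follows from the Leray spectral sequences.
\end{proof}

\section{The factorization theorem}\label{SecFact}

This section is devoted to the following result.

\begin{theorem}\label{factorization}
Let $X$ be a smooth projective variety and $E\to X$ a fibration whose fibre is connected and has finite homotopy groups. Let $f:K\to E$ be a map from a finite connected complex, and let $d\geq\max(2,\dim K)$. Then there are a smooth projective variety $X'$ of dimension $d$ and maps
\[K\lra X'\lra E\]
such that:
\begin{enumerate}[(1)]
\item The composite is homotopic to $f$.
\item The map $X'\to E\to X$ is a morphism of varieties.
\item The map $\pi_1(X')\to\pi_1(E)$ is an isomorphism.
\end{enumerate}
\end{theorem}

Until Section \ref{SecProof} we assume that $E\to X$ is a finite fibration. We regard $K$ as a space over $X$, so that $f$ is a lift of $K$.

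\subsection{Smooth affine models}

\begin{prop}\label{affine}
There are a smooth affine variety $U$, a dominant morphism $U\to J$ and a map $K\to U$ over $X$ such that $f$ extends to $U$.
\end{prop}
\begin{proof}
The bundle $J\to X$ has contractible fibres, so $K\to X$ lifts to $J$. By Lemmas \ref{extension} and \ref{continuous}, $f$ extends to an affine scheme $Z$ of finite type over $J$. Choose a closed immersion $Z\subset J\times\Af^n$ over $J$. By Lemmas \ref{extension} and \ref{henselian}, the lift extends further to an affine \'etale neighbourhood of $Z$. Let $U$ be the connected component of this neighbourhood which contains the image of $K$. It is smooth over $J$.
\end{proof}

\subsection{Changing the general fibre}
We say that a morphism to $X$ \textit{has unirational fibres} if it is dominant and its general fibre is irreducible and unirational. We will enlarge $U$ to a variety with this property, starting with an open subset of $U$.

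Recall that a group $\Gamma$ is \textit{good} if $H^*(\wh\Gamma,A)\to H^*(\Gamma,A)$ is an isomorphism for every finite $\Gamma$-module $A$, where $\wh\Gamma$ is the profinite completion. Iterated extensions of finitely generated free groups are good and residually finite. Among residually finite groups, goodness is preserved by commensurability and by finite free products (see \cite[I.2.6]{Se2} and \cite[Section 3]{GJZ}). Recall also that every smooth variety has a basis of affine open sets, the \textit{Artin neighbourhoods}, which are aspherical and whose fundamental groups are such iterated extensions \cite[XI]{SGA4}.

\begin{lemma}\label{generic}
Let $U$ be a smooth variety, dominant over $X$, with a lift $u$. There are a dense open subset $U^0\subset U$, a smooth affine variety $V\to X$ with unirational fibres, and a morphism $s:U^0\to V$ over $X$, such that $u|U^0$ extends to $V$.
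\end{lemma}
\begin{proof}
Choose Artin neighbourhoods $X^0\subset X$ and $U^0\subset U$ such that $U^0$ maps to $X^0$, and put $\pi=\pi_1(X^0)$. Let $T$ be the wedge of $U^0$ with finitely many circles, mapped to $X^0$ so that the circles generate $\pi$. The fibre of $E\to X$ is connected, so $u|U^0$ extends to $T$. The space $T$ is aspherical. Its fundamental group $\Lambda$ is the free product of $\pi_1(U^0)$ and a free group, so it is good, and $\Lambda\to\pi$ is surjective.

For a normal subgroup $M\subset\Lambda$ of finite index with image $\ov M\subset\pi$, put
\[G=\Lambda/M,\qquad \Pi=\pi/\ov M,\qquad \Gamma_M=\pi\times_\Pi G.\]
The group $\Gamma_M$ is good, since it contains $\ov M$ with finite index. The natural map $\Lambda\to\Gamma_M$ is surjective, so $\wh\Lambda\to\varprojlim_M\wh\Gamma_M$ is surjective. It is also injective, since $\wh\Gamma_M$ maps onto $\Lambda/M$. For every finite $\pi$-module $A$ we obtain
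\[\varinjlim_M H^*(\Gamma_M,A)\cong\varinjlim_M H^*(\wh\Gamma_M,A)\cong H^*(\wh\Lambda,A)\cong H^*(\Lambda,A).\]
Thus the spaces $B\Gamma_M$, viewed over $B\pi\simeq X^0$, form an approximation of $T$. By Lemma \ref{extension}, the lift extends to $B\Gamma_M$ for some $M$, which we now fix.

Let $\wt X\to X^0$ be the connected Galois cover with group $\Pi$, and let $G$ act on it through $\Pi$. The Borel construction $\wt X_{hG}$ is equivalent to $B\Gamma_M$ over $X^0$. Up to homotopy over $X^0$, a map $U^0\to\wt X_{hG}$ is the same as a principal $G$-cover $\wt U\to U^0$ with an equivariant map $\wt U\to\wt X$ over $X^0$. Take the data corresponding to $U^0\to T\to B\Gamma_M$. They are algebraic, since they only involve finite covers and maps between them.

Let $W$ be a faithful complex representation of $G$, and $W^0\subset W$ a dense invariant affine open subset on which $G$ acts freely. Define
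\[V=(\wt X\times W^0)/G.\]
This is a smooth affine variety. Its fibres over $X^0$ are isomorphic to the unirational variety $W^0/\Ker(G\to\Pi)$. The principal cover $\wt X\times W^0\to V$ and its projection to $\wt X$ define a map $V\to\wt X_{hG}$ over $X^0$, and hence a lift of $V$.

The vector bundle $(\wt U\times W)/G$ over $U^0$ contains $(\wt U\times W^0)/G$ as a dense open subset. Since $\CC(U)$ is infinite, this open subset has a section after shrinking $U^0$. We thus get an equivariant morphism $\wt U\to W^0$. Together with $\wt U\to\wt X$, it induces $s:U^0\to V$. The composite $U^0\to V\to\wt X_{hG}$ corresponds to the original cover $\wt U$ and the original map to $\wt X$. Hence the lift of $V$ extends $u|U^0$.
\end{proof}

We next glue $U$ to $V$ along $U^0$. The pushout exists as a scheme \cite{Fe}, but it is not in general of finite type. We replace it by a model which is smooth along $U$, using a dilatation as in N\'eron's smoothening process \cite[Chapter 3]{BLR}.

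\begin{prop}\label{gluing}
Let $U$ be a smooth affine variety, dominant over $J$, with a lift $u$. There are a smooth quasi-projective variety $Y\to X$ with unirational fibres and a closed immersion $U\to Y$ over $X$, such that $u$ extends to $Y$. We may take $\dim Y\geq2$.
\end{prop}
\begin{proof}
Take $s:U^0\to V$ as in Lemma \ref{generic}. Replacing $V$ by $V\times_XJ$, we may assume that $s$ is a morphism over $J$. Shrink $U^0$ to a principal open set $\{g\neq0\}$ of $U$ on which $\Omega^1_U$ and $s^*\Omega^1_V$ are free. Choose a closed immersion $\iota:U^0\to\Af^n$ with $n\geq1$, and replace $s$ by
\[(s,g,\iota):U^0\lra V\times\GG_m\times\Af^n.\]
This is a closed immersion whose conormal bundle is stably free. After adding further affine coordinates which vanish on $U^0$, the conormal bundle becomes free. We keep the name $V$ for the target, which still has unirational fibres and carries a lift extending $u|U^0$. The coordinate on $\GG_m$ is a unit $t\in\Oo(V)$ with $s^*t=g$.

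Let $R$ and $T$ be as in Lemma \ref{milnor}, and let $I\subset R$ be the ideal of $s(U^0)$ in $\Oo(V)$. We have $t\in R$ and $R[1/t]=\Oo(V)$. Therefore every sufficiently large finitely generated $\Oo(J)$-subalgebra $S\subset R$ satisfies
\begin{equation}\label{large}
t\in S,\qquad S[1/t]=\Oo(V),\qquad S/I_S=\Oo(U),
\end{equation}
where $I_S=I\cap S$. For such an $S$, the variety $\Spec S$ contains $V$ as an open subset and $U$ as a closed subvariety. The lifts of $U$ and $V$ are homotopic over $X$ on $U^0$, so they define a lift of $T$. By Lemmas \ref{extension} and \ref{milnor}, it extends to $\Spec S$ for some $S$ satisfying \eqref{large}. It then extends to $\Spec S'$ for every finitely generated $S'$ with $S\subset S'\subset R$. We will choose $S'$ to be smooth along $U$.

Put $r=\dim V-\dim U$. Since $I=I_S[1/t]$ and $I/I^2$ is free over $\Oo(U^0)$, there are $z_1,\dots,z_r\in I_S$ whose classes form a basis of $I/I^2$. Let $f_1,\dots,f_m$ generate the ideal $I_S$. Clearing denominators, we find an integer $a\geq0$ and elements $c_{ji},q_{jkl}\in S$ with
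\begin{equation}\label{relation}
t^af_j=\sum_i c_{ji}z_i+\sum_{k,l}q_{jkl}f_kf_l\qquad\text{for all }j.
\end{equation}
The elements $z_i'=z_i/t^{2a}$ and $f_j'=f_j/t^a$ belong to $I$, and hence to $R$. Let $S'$ be the $S$-algebra which they generate. It satisfies \eqref{large}, and the ideal $I_{S'}$ is generated by the $z_i'$ and the $f_j'$. Dividing \eqref{relation} by $t^{2a}$ gives
\[f_j'=\sum_i c_{ji}z_i'+\sum_{k,l}q_{jkl}f_k'f_l'.\]
Thus $I_{S'}/I_{S'}^2$ is generated by $z_1',\dots,z_r'$. At a closed point of $U$, the cotangent space of $\Spec S'$ therefore has dimension at most $\dim U+r$. This is the dimension of the variety $\Spec S'$, which is consequently smooth along $U$.

Let $Y$ be the smooth locus of $\Spec S'$. It contains $U$, and $u$ extends to it. It also contains $V$ as a dense open subset, so it has unirational fibres.
\end{proof}

\subsection{Compactification}
We first correct the fundamental group by adding affine spaces at infinity.

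\begin{prop}\label{cells}
Let $Y\to X$ be a smooth quasi-projective variety of dimension $n\geq2$ with unirational fibres, and let $y$ be a lift of $Y$. There is an open immersion $Y\subset Y'$ of smooth quasi-projective varieties over $X$ such that $y$ extends to $Y'$ and $\pi_1(Y')\to\pi_1(X)$ is an isomorphism.
\end{prop}
\begin{proof}
Choose a smooth projective compactification $\ov Y$, with a morphism to $X$, such that $D=\ov Y-Y$ is a simple normal crossings divisor. A surjective morphism of smooth projective varieties with rationally connected general fibre induces an isomorphism on fundamental groups \cite[Theorem 5.2]{Ko}. Hence $\pi_1(\ov Y)\cong\pi_1(X)$.

On each component $D_i$ of $D$ choose a smooth point of $D$. Blow up these points, and let $Y'$ be the complement of the strict transform of $D$. Then $Y'-Y$ is a disjoint union of closed smooth divisors $A_i\cong\Af^{n-1}$. In local coordinates $x_1,\dots,x_n$ with $D_i=\{x_1=0\}$, a neighbourhood of $A_i$ has coordinates $x_1,x_2/x_1,\dots,x_n/x_1$, and $A_i=\{x_1=0\}$. Thus the boundary of a small disc normal to $A_i$ is a meridian of $D_i$.

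Since the $A_i$ are contractible, $Y'$ is obtained from $Y$, up to homotopy, by attaching one $2$-cell along each of these meridians. They normally generate the kernel of the surjection $\pi_1(Y)\to\pi_1(\ov Y)$, so $\pi_1(Y')\cong\pi_1(\ov Y)$. The lift extends over the $2$-cells because the fibre of $E\to X$ is simply connected.
\end{proof}

The next lemma is the Godeaux--Serre construction for stacks, in the form used by Kresch and Vistoli \cite{KV}.

\begin{lemma}\label{lefschetz}
Let $\Xx$ be a connected smooth proper Deligne--Mumford stack with projective coarse space. Assume that there is a vector bundle $\Vv$ on whose fibres the stabilizers act faithfully. For every $d\geq2$ there are a smooth projective variety $X'$ of dimension $d$ and a morphism $X'\to\Xx$ such that $\pi_1(X')\cong\pi_1(|\Xx|)$ and every map to $|\Xx|$ from a complex of dimension at most $d$ lifts, up to homotopy, to $X'$.
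\end{lemma}
\begin{proof}
Take $r>d$ and let $\Pp=\PP(\Oo^{r}\oplus\Vv^{r})$. The bundle $\Pp\to\Xx$ has a section and simply connected fibres, so it suffices to find a $d$-connected map $X'\to|\Pp|$ given by a morphism.

For a non-trivial element of a stabilizer, every eigenspace in the fibre of $\Oo^r\oplus\Vv^r$ has codimension at least $r$. Hence the open substack $P^0\subset\Pp$ of points with trivial stabilizer has complement of codimension at least $r$, and $P^0\to|\Pp|$ is $(2r-1)$-connected.

The coarse space $P$ of $\Pp$ is projective, since a power of $\Oo(1)$ descends to a line bundle which is ample relative to the coarse space of $\Xx$. It contains $P^0$ as a smooth open subset. A general linear section $X'\subset P$ of dimension $d<r$ misses $P-P^0$, so it is a smooth projective subvariety of $P^0$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II, 1.2]{GM}, the inclusion $X'\to P^0$ is $d$-connected.
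\end{proof}

\subsection{Proof of the factorization theorem}\label{SecProof}

\begin{proof}[Proof of Theorem \ref{factorization}]
Assume first that $E\to X$ is a finite fibration. Propositions \ref{affine}, \ref{gluing} and \ref{cells} give maps $K\to U\to Y\to Y'$ over $X$ such that $f$ extends to $Y'$ and $\pi_1(Y')\cong\pi_1(X)$. Choose a compactification of $Y'$ over $X$ with simple normal crossings boundary. By Lemmas \ref{extension} and \ref{roots}, the lift extends to $|\Yy_m|$ for one of the associated root stacks. In the sequence
\[\pi_1(Y')\lra\pi_1(|\Yy_m|)\lra\pi_1(X),\]
the first map is surjective, since $Y'$ is dense and open in the smooth stack $\Yy_m$, and the composite is bijective. So both maps are bijective. Apply Lemma \ref{lefschetz} to $\Yy_m$. The map $K\to|\Yy_m|$ lifts to $X'$, and $X'\to|\Yy_m|\to E$ has the required properties, since $\pi_1(E)\cong\pi_1(X)$.

Assume next that the fibre $F$ is simply connected, with possibly infinitely many non-zero homotopy groups. The Moore--Postnikov stage $E_{2d}\to X$ is a finite fibration, and $E\to E_{2d}$ is $(2d+1)$-connected. The previous case gives $K\to X'\to E_{2d}$. Since $X'$ has real dimension $2d$, the second map lifts to $E$. Since $\dim K\leq d$, the map $[K,E]\to[K,E_{2d}]$ is injective, and so $K\to X'\to E$ is homotopic to $f$.

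In the general case, put $G=\pi_1(F)$ and consider the first Moore--Postnikov stage $E\to E_1\to X$. The local sections of $E_1\to X$ form a gerbe locally equivalent to $BG$. In both the classical and the \'etale topology, such gerbes are described as follows \cite{Gi}. The band is an $\mathrm{Out}(G)$-torsor, and its centre is a finite local system $\Zz$. The obstruction to realizing the band lies in $H^3(X,\Zz)$, and the realizations form a torsor under $H^2(X,\Zz)$. These data agree in the two topologies. Hence $E_1\simeq|\Xx|$ over $X$, for an algebraic gerbe $\Xx\to X$.

The stack $\Xx$ is a smooth proper Deligne--Mumford stack with coarse space $X$. In characteristic zero, every smooth separated Deligne--Mumford stack with quasi-projective coarse space is a quotient stack \cite[Theorem 4.4]{Kr}. So $\Xx$ has a vector bundle on which its stabilizers act faithfully. Lemma \ref{lefschetz} gives a smooth projective variety $X_1\to\Xx$ with $\pi_1(X_1)\cong\pi_1(E_1)\cong\pi_1(E)$, to which $K\to E_1$ lifts. Let $E'\to X_1$ be the homotopy pullback of $E\to E_1$. Its fibre is the universal cover of $F$, and $f$ lifts to $E'$. It remains to apply the previous case to $E'\to X_1$.
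\end{proof}

\section{Retracts of smooth projective varieties}\label{SecRetracts}

A space $K$ is a \textit{homotopy retract} of $X$ if there are maps $K\to X\to K$ whose composite is homotopic to the identity. In this section we combine Theorem \ref{factorization} with the existence of many maps between formal complexes.

\subsection{From rational to integral retracts}

\begin{prop}\label{retract}
Let $K$ be a finite connected complex, and $\varphi:K\to L$ a map whose homotopy fibre is connected and has finite homotopy groups. Assume that $\varphi$ factors up to homotopy through a smooth projective variety $X$. Then for every $d\geq\max(2,\dim K)$, the complex $K$ is a homotopy retract of a smooth projective variety $X'$ of dimension $d$. If $K$ and $X$ are simply connected, then $X'$ may be taken simply connected.
\end{prop}
\begin{proof}
Write $\varphi\simeq ri$, with $i:K\to X$ and $r:X\to L$. Let $E$ be the homotopy pullback of $r$ and $\varphi$. The fibre of $E\to X$ is the homotopy fibre of $\varphi$. The pair $(i,\mathrm{id}_K)$ and the homotopy $ri\simeq\varphi$ define a section $f:K\to E$ of the projection $E\to K$. Theorem \ref{factorization} factors $f$ through $X'$, and the composite
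\[K\lra X'\lra E\lra K\]
is homotopic to the identity.

If $X$ is simply connected, then $\pi_1(X')\cong\pi_1(E)$ is finite. The universal cover of $X'$ is then a smooth projective variety, and $K$ lifts to it when $K$ is simply connected.
\end{proof}

A rational equivalence between simply connected finite complexes has a connected homotopy fibre with finite homotopy groups, so the proposition applies to it. To produce such equivalences we use the following result. Formal spaces have positive weights \cite[Theorem 12.7]{Su}, so it is a special case of \cite[Theorem B]{Mn}.

\begin{theorem}[\cite{Mn}]\label{manin}
Let $K$ and $K'$ be formal simply connected finite complexes with the same rational homotopy type. Then there are rational equivalences $K\to K'$ and $K'\to K$.
\end{theorem}

\begin{lemma}\label{formal}
A simply connected finite complex which is a homotopy retract of a smooth projective variety is formal.
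\end{lemma}
\begin{proof}
Let $i:K\to X$ and $r:X\to K$ satisfy $ri\simeq\mathrm{id}$, and let $M_K$ be the minimal model of $K$. The variety $X$ is formal over $\QQ$, by \cite{DGMS} and \cite[Theorem 12.1]{Su}. Hence there is a morphism of dg-algebras $M_K\to H^*(X,\QQ)$ inducing $r^*$. Its composite with $i^*$ is a quasi-isomorphism $M_K\to H^*(K,\QQ)$.
\end{proof}

\begin{theorem}\label{invariance}
Let $K$ and $K'$ be simply connected finite complexes with the same rational homotopy type. If $K$ is a homotopy retract of a smooth projective variety, then so is $K'$.
\end{theorem}
\begin{proof}
Let $K$ be a retract of $X$. Both complexes are formal by Lemma \ref{formal}. Theorem \ref{manin} gives a rational equivalence
\[K'\lra K\lra X\lra K\lra K',\]
and Proposition \ref{retract} applies.
\end{proof}

For simply connected varieties the condition can be read from the cohomology algebra. We need the following standard fact.

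\begin{lemma}\label{finitemodel}
Let $P$ be a simply connected space whose total rational homology is finite dimensional. Every map from a finite connected complex to $P$ factors through a rational equivalence $P_1\to P$, where $P_1$ is a simply connected finite complex.
\end{lemma}
\begin{proof}
After attaching $2$-cells, we may assume that the source $L$ is simply connected. The relative homology $H_*(P,L;\QQ)$ is finite dimensional. In the lowest degree $n$ where it is non-zero, it equals $\pi_n(P,L)\otimes\QQ$, by the rational Hurewicz theorem. Attach $n$-cells to $L$ along elements of $\pi_n(P,L)$ representing a basis. This kills $H_n(P,L;\QQ)$ and leaves the other relative rational homology groups unchanged. The process stops after finitely many steps.
\end{proof}

\begin{theorem}\label{main}
Let $K$ be a simply connected finite complex and let $d\geq\max(2,\dim K)$. The following are equivalent:
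\begin{enumerate}[(1)]
\item $K$ is a homotopy retract of a simply connected smooth projective variety.
\item $K$ is a homotopy retract of a simply connected smooth projective variety of dimension $d$.
\item $K$ is formal, and there is a simply connected smooth projective variety $X$ such that $H^*(K,\QQ)$ is a retract of $H^*(X,\QQ)$ as a graded algebra.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (2) implies (1), and (1) implies (3) by Lemma \ref{formal}. Assume (3). Since $K$ and $X$ are formal, the two morphisms of algebras are induced by maps of rationalizations
\[K_\QQ\stackrel{i_0}{\lra}X_\QQ\stackrel{r_0}{\lra}K_\QQ,\]
and $r_0i_0$ is an equivalence.

By Lemma \ref{finitemodel}, the map $X\to X_\QQ\to K_\QQ$ factors as $X\to K_1\to K_\QQ$, where $K_1$ is a simply connected finite complex and the second map is a rational equivalence.

Let $P$ be the universal cover of the homotopy pullback of $K\to K_\QQ\to X_\QQ$ and $X\to X_\QQ$. The homotopy fibre of $X\to X_\QQ$ is connected and has torsion homotopy groups. Hence $P\to K$ is a rational equivalence, under which $P\to X$ rationalizes to $i_0$. Lemma \ref{finitemodel} gives a rational equivalence $K_2\to P$ from a simply connected finite complex.

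The composite $K_2\to X\to K_1$ rationalizes to $r_0i_0$. By Theorem \ref{manin} there are rational equivalences $K\to K_2$ and $K_1\to K$. We obtain a rational equivalence
\[K\lra K_2\lra X\lra K_1\lra K,\]
and (2) follows from Proposition \ref{retract}.
\end{proof}

\subsection{Applications}
We give three consequences, which concern finite complexes, spaces with finite homotopy groups, and cochain algebras.

\subsubsection*{Suspensions, $H$-spaces and torsion complexes}
We first verify the algebraic condition for wedges of spheres.

\begin{lemma}\label{wedge}
Let $K$ be a finite wedge of spheres of dimension at least $2$. Then $H^*(K,\QQ)$ is a retract of the cohomology algebra of a simply connected smooth projective variety.
\end{lemma}
\begin{proof}
It suffices to find a simply connected $X$ and a graded subspace $B\subset H^{>0}(X,\QQ)$, isomorphic to $H^{>0}(K,\QQ)$, which satisfies $B\cdot B=0$ and injects into the space of indecomposables. Indeed, a graded linear retraction from the indecomposables onto $B$ then defines a retraction of algebras.

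By Meyer's theorem, an indefinite rational quadratic form of rank at least $5$ is isotropic. Hence for a smooth surface $S\subset\PP^3$ of large degree, $H^2(S,\QQ)$ contains an isotropic subspace $B_2$ of dimension $b_2(K)$. For each sphere of $K$ of dimension $k_i\geq3$, choose a smooth hypersurface $Z_i\subset\PP^{k_i-1}$ of large degree and a non-zero primitive class $z_i\in H^{k_i-2}(Z_i,\QQ)$ with $z_i^2=0$. The last condition is automatic for odd $k_i$. For even $k_i$ it is achieved by Meyer's theorem, since the primitive form is indefinite by the Hodge--Riemann relations.

For $n$ large, embed the spaces $\PP^{k_i-1}$ as disjoint linear subspaces of $\{s\}\times\PP^n$, where $s\in S$. Let $X$ be the blow-up of $S\times\PP^n$ along the $Z_i$, with exceptional divisors $D_i$. It is simply connected. Let $v_i\in H^{k_i}(X,\QQ)$ be the Gysin image of the pullback of $z_i$ to $D_i$, and let $B$ be spanned by $B_2$ and the $v_i$. The $D_i$ are disjoint, $B_2$ restricts to zero on them, and $z_i^2=0$. Hence $B\cdot B=0$.

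Classes of degree $2$ are indecomposable, since $H^1(X,\QQ)=0$. In degrees at most $k_i$ we have $H^*(D_i)=H^*(Z_i)[\zeta]$, where $\zeta$ is the restriction of the class of $D_i$. Let $h$ be the hyperplane class of $Z_i$. The cohomology of $X$ is spanned by pullbacks from $S\times\PP^n$ and Gysin images from the $D_j$. So every class of positive degree restricts on $D_i$ to an element of
\[h\,\QQ[h]+\zeta\,H^*(Z_i)[\zeta].\]
In the restriction of a decomposable class, the coefficient of $\zeta$ therefore lies in $hH^*(Z_i)$. On the other hand, $v_i$ restricts to $\zeta z_i$, the other $v_j$ restrict to zero, and $z_i\notin hH^*(Z_i)$ because it is primitive. Thus the $v_i$ are linearly independent modulo decomposables.
\end{proof}

\begin{corollary}\label{spheres}
Let $K$ be a simply connected finite complex with the rational homotopy type of a finite product, each of whose factors is a wedge of spheres or a simply connected smooth projective variety. Then $K$ is a homotopy retract of a simply connected smooth projective variety of dimension $\max(2,\dim K)$. This holds in particular if $K$ is a suspension, an $H$-space, or has finite reduced homology groups.
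\end{corollary}
\begin{proof}
Condition (3) of Theorem \ref{main} is stable under products and holds for each factor. A simply connected suspension is rationally a wedge of spheres, and a finite $H$-space is rationally a product of odd spheres.
\end{proof}

In particular, every finite spectrum is, after suspension, a wedge summand of the suspension spectrum of a simply connected smooth projective variety.

\subsubsection*{Spaces with finite homotopy groups}
Serre's theorem extends from finite groups to arbitrary Postnikov systems of finite groups.

\begin{corollary}\label{serre}
Let $Y$ be a connected space with finite homotopy groups and let $d\geq2$. There are a smooth projective variety $X$ of dimension $d$ and a map $X\to Y$ which is an isomorphism on $\pi_1$ and has a homotopy section over the $d$-skeleton of $Y$. In degrees less than $d$, this map is split surjective on homotopy groups and split injective on cohomology with any local coefficients.
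\end{corollary}
\begin{proof}
The space $Y$ has a CW model with finite skeleta. Apply Theorem \ref{factorization} to the fibration of $Y$ over a point and to the inclusion of its $d$-skeleton.
\end{proof}

\subsubsection*{Cochain algebras with finite coefficients}
Our last result needs no hypothesis on the rational homotopy type.

\begin{corollary}\label{tower}
Let $K$ be a simply connected finite complex and let $d\geq\max(2,\dim K)$. There is a tower $X_1\leftarrow X_2\leftarrow\cdots$ of simply connected smooth projective varieties of dimension $d$ and morphisms of varieties, with maps $K\to X_n$ compatible up to homotopy, such that for every prime $p$ the induced map
\[\operatorname*{hocolim}_n\, C^*(X_n,\FF_p)\lra C^*(K,\FF_p)\]
is a quasi-isomorphism of $E_\infty$-algebras.
\end{corollary}
\begin{proof}
Let $X_0$ be a point, and assume that $K\to X_n$ has been constructed. Consider the finitely many classes in $H^*(X_n,\FF_p)$, for $p\leq n$, which vanish on $K$. The non-zero ones have degree at least $2$. Let $E'$ be the homotopy fibre of the map from $X_n$ to a product of Eilenberg--MacLane spaces which they define. Let $E$ be the product of $E'$ with one space $K(\FF_p,i)$ for each non-zero class in $H^i(K,\FF_p)$, where $p\leq n$ and $i\geq2$.

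The fibre of $E\to X_n$ is connected and has finite homotopy groups. The map $K\to X_n$ lifts to $E'$, and together with the chosen classes it defines $K\to E$. Apply Theorem \ref{factorization} to this map. The resulting variety has finite fundamental group, and we let $X_{n+1}$ be its universal cover, to which $K$ lifts.

For $p\leq n$, every class in $H^*(X_n,\FF_p)$ which vanishes on $K$ vanishes on $X_{n+1}$, and $H^*(X_{n+1},\FF_p)\to H^*(K,\FF_p)$ is surjective. Hence $\varinjlim_n H^*(X_n,\FF_p)\cong H^*(K,\FF_p)$ for all $p$. Replacing the tower by a tower of fibrations, we may take the maps from $K$ to be strictly compatible. The colimit of the cochain algebras then maps to $C^*(K,\FF_p)$ by a quasi-isomorphism of $E_\infty$-algebras.
\end{proof}

\begin{example}
Suppose that a Massey product of any length is defined in $H^*(K,\FF_p)$ and does not contain zero. Massey products are invariant under quasi-isomorphisms, and a defining system in a filtered colimit comes from a finite stage. So for large $n$ the product is defined on $X_n$, and it does not contain zero there, by naturality. Thus every non-trivial mod $p$ Massey product on a simply connected finite complex of dimension $d\geq 2$ is the pullback of a non-trivial Massey product on a simply connected smooth projective $d$-fold. The same argument, combined with \cite{DGMS}, shows that Corollary \ref{tower} fails with rational coefficients whenever $K$ has a non-trivial rational Massey product.
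\end{example}

\begin{thebibliography}{99}

\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Lecture Notes in Math. 269, 270, 305, Springer, 1972--1973.

\bibitem{AH} M. F. Atiyah and F. Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962), 25--45.

\bibitem{Be} O. Benoist, \emph{\'Etale cohomology of algebraic varieties over Stein compacta}, arXiv:2305.06054.

\bibitem{BM} B. Bhatt and A. Mathew, \emph{The arc-topology}, Duke Math. J. \textbf{170} (2021), 1899--1988.

\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{Ca} C. Cadman, \emph{Using stacks to impose tangency conditions on curves}, Amer. J. Math. \textbf{129} (2007), 405--427.

\bibitem{CSST} D. Carchedi, S. Scherotzke, N. Sibilla and M. Talpo, \emph{Kato--Nakayama spaces, infinite root stacks and the profinite homotopy type of log schemes}, Geom. Topol. \textbf{21} (2017), 3093--3158.

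\bibitem{CC} D. Chataur and J. Cirici, \emph{Sheaves of $E$-infinity algebras and applications to algebraic varieties and singular spaces}, Trans. Amer. Math. Soc. \textbf{375} (2022).

\bibitem{CH} J. Cirici and G. Horel, \emph{\'Etale cohomology, purity and formality with torsion coefficients}, arXiv:1806.03006.

\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan and D. Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. \textbf{29} (1975), 245--274.

\bibitem{Ek1} T. Ekedahl, \emph{Two examples of smooth projective varieties with non-zero Massey products}, Lecture Notes in Math. 1183, Springer, 1986, 128--132.

\bibitem{Ek2} T. Ekedahl, \emph{Approximating classifying spaces by smooth projective varieties}, arXiv:0905.1538.

\bibitem{Fe} D. Ferrand, \emph{Conducteur, descente et pincement}, Bull. Soc. Math. France \textbf{131} (2003), 553--585.

\bibitem{Ga} O. Gabber, \emph{Affine analog of the proper base change theorem}, Israel J. Math. \textbf{87} (1994), 325--335.

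\bibitem{Gi} J. Giraud, \emph{Cohomologie non ab\'elienne}, Springer, 1971.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{GJZ} F. Grunewald, A. Jaikin-Zapirain and P. Zalesskii, \emph{Cohomological goodness and the profinite completion of Bianchi groups}, Duke Math. J. \textbf{144} (2008), 53--72.

\bibitem{HHL} P. Haine, T. Holzschuh, M. Lara, C. Mair, L. Martini and S. Wolf, \emph{The condensed homotopy type of a scheme}, with an appendix by B. Zavyalov, arXiv:2510.07443.

\bibitem{HW} R. Hu and G. Wang, \emph{$\QQ_p$-homotopy types and applications to topology and algebraic geometry}, arXiv:2608.25389.

\bibitem{Jo} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. 341, Springer, 1973, 293--316.

\bibitem{Ko} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993), 177--215.

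\bibitem{Kr} A. Kresch, \emph{On the geometry of Deligne--Mumford stacks}, Proc. Sympos. Pure Math. 80, Part 1, Amer. Math. Soc., 2009, 259--271.

\bibitem{KV} A. Kresch and A. Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004), 188--192.

\bibitem{Ma1} M. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001), 43--94.

\bibitem{Ma2} M. Mandell, \emph{Cochains and homotopy type}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{103} (2006), 213--246.

\bibitem{Mn} F. Manin, \emph{Positive weights and self-maps}, Proc. Amer. Math. Soc. \textbf{150} (2022), arXiv:2108.02173.

\bibitem{Mo} J. Morgan, \emph{The algebraic topology of smooth algebraic varieties}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{48} (1978), 137--204.

\bibitem{No} B. Noohi, \emph{Homotopy types of topological stacks}, Adv. Math. \textbf{230} (2012), 2014--2047.

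\bibitem{RT} Y. Rudyak and A. Tralle, \emph{On Thom spaces, Massey products and non-formal symplectic manifolds}, arXiv:math/9907035.

\bibitem{Se1} J.-P. Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 24--53.

\bibitem{Se2} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem{Su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{47} (1977), 269--331.

\bibitem{Ya} N. Yagita, \emph{Approximations of Eilenberg--MacLane spaces by smooth projective varieties}, arXiv:2203.15768.

\end{thebibliography}

\end{document}
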